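\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}{Conjecture}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\bG}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\bu}{\mathbf u}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title[Logarithmic diameter for random generators]{Logarithmic diameter for random generators of compact simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost every pair of elements of a compact simple Lie group fills the group at the optimal rate: the words of length $O(\log(1/\varepsilon))$ are $\varepsilon$-dense. Thus the Solovay--Kitaev bound holds with exponent $1$ for almost every gate set.

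The same is true for almost every generating set of a compact open subgroup of a simple group over a non-archimedean local field, provided that the adjoint representation is irreducible. In particular, random generators give Cayley graphs of logarithmic diameter along the towers ${\rm SL}(m,\Z/p^j)$ and along the tower of $2$-groups of Peyerimhoff and Vdovina.
\end{abstract}

\maketitle

\section{Introduction}

Peyerimhoff and Vdovina \cite{PV} constructed a tower of expanders of vertex degree $4$ from the congruence quotients of a compact matrix group over $\F_2((1/y))$. Their two generators are very special, since they generate a group with property (T). One would like to know how much of the good behaviour of such a tower survives when the generators are picked at random.

For compact Lie groups this is an old problem. Gamburd, Jakobson and Sarnak \cite{GJS} asked whether generic elements of ${\rm SU}(2)$ have a spectral gap. A spectral gap is known for dense subgroups with algebraic entries \cite{BG1,BS}, and there are analogous results in ${\rm SL}(m,\Z_p)$ \cite{BG2}, but such generators form a null set. Random pairs do give expanders in finite simple groups of Lie type of bounded rank \cite{BGGT} (see \cite{BB} for recent work on arbitrary generators). There the field grows, whereas in a tower the residue field is fixed.

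The basic geometric consequence of expansion is logarithmic diameter. In a compact Lie group this means that the words of length $O(\log(1/\varepsilon))$ are $\varepsilon$-dense. Harrow, Recht and Chuang \cite{HRC} call such generating sets efficiently universal, and it has been open whether a random set is of this kind. For arbitrary generators, the Solovay--Kitaev theorem \cite{Ki} gives the length $O(\log^\alpha(1/\varepsilon))$, and Kuperberg \cite{Ku} showed that every $\alpha>1.4404\ldots$ is admissible. Polylogarithmic bounds for congruence towers were obtained in \cite{GS,Di,Br}. To our knowledge, the exponent $1$ was not known for almost all generators of any of these groups.

In this article we obtain the exponent $1$ for almost all generators. Let $k$ be $\R$ or a non-archimedean local field. Let $\bG$ be a connected, absolutely almost simple $k$-group of dimension $d$ whose adjoint representation is absolutely irreducible. The last condition is automatic in characteristic zero, and it holds for the forms of ${\rm SL}(m)$ in characteristic $p\nmid m$. Let $G$ be a compact open subgroup of $\bG(k)$. For $k=\R$ these are precisely the compact connected simple Lie groups. We measure distances in $G$ in some closed embedding of $\bG$ into a matrix group; all choices are bi-Lipschitz equivalent. For a finite set $S\subset G$, let $B_S(R)$ be the set of products of at most $R$ elements of $S\cup S^{-1}$, and put
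$$ D_S(t):=\min\{R\ge 0 : B_S(R)\ \text{is $e^{-t}$-dense in $G$}\}. $$

\begin{thm}\label{main}
There is a constant $C_d$, depending only on $d$, with the following property. Let $r\ge2$. For Haar-almost every $S\in G^r$ which generates a dense subgroup of $G$, we have
$$ \limsup_{t\to\infty}\frac{D_S(t)}{t}\le C_d. $$
\end{thm}

Counting words gives $D_S(t)\ge dt/\log(2r+1)-O(1)$, so the theorem is sharp up to the constant. For $k=\R$ almost every tuple generates a dense subgroup. Hence \emph{almost every pair of gates in ${\rm SU}(m)$, together with their inverses, is efficiently universal}. The consequences for Cayley graphs are stated in Section \ref{towers}. We do not prove that random generators have a spectral gap, and we give no efficient algorithm for finding the short words.

The usual route to such a theorem starts from the conjecture of \cite{GJS} that, for a random pair, nontrivial words of length $\ell$ stay at distance $e^{-O(\ell)}$ from the identity. The known bound, due to Kaloshin and Rodnianski \cite{KR}, is $e^{-O(\ell^2)}$. We avoid this conjecture by making use of its possible failure. Fix a precision $e^{-N}$ and let $\ell$ be the first length at which two words of a suitable family come this close. Just below that length we have exponentially many separated words. In Section \ref{random} we show that, for a random pair, one close encounter forces words of length $O(\ell)$ to occur at \emph{all intermediate distances} from the identity. In Section \ref{construction} we conjugate $O(N/\ell)$ of these small elements by the separated words, and so fill a whole range of scales with words of length $O(N)$. A smaller $\ell$ means more factors, but each factor is shorter in proportion.

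Several ideas are borrowed. The covering argument in Lemma \ref{poly} is in the spirit of Sprind\v zuk \cite{Sp} and of Kleinbock and Margulis \cite{KM}, and our deformation of a pair is a twist flow as in \cite{Go}. Steering with conjugates of small elements of prescribed size is the strategy of \cite{Ku}. Proposition \ref{entropy} combines Bourgain's regularisation of trees \cite{Bou}, Marstrand's averaging over projections, and the local entropy averages of Hochman and Shmerkin \cite{HS}. No sum-product theorem is needed, which is why all local fields can be treated together.

\section{Short words in a random pair}\label{random}

We assume that $\bG$ is adjoint; the general case is deduced at the end of Section \ref{construction}. Let $\g$ be its Lie algebra over $k$, with basis $e_1,\dots,e_d$. We regard $G$ as a group of matrices in $E:={\rm End}_k(\g)$.

If $k\ne\R$, we give its ring of integers measure $1$ and normalise the absolute value so that the measure of a ball equals its diameter. The absolute value is extended to $\bar k$, and $|\cdot|$ also denotes the maximum norm on vectors and matrices. Multiplication by an element of $G$ changes norms by a bounded factor. We will use repeatedly that a proper Zariski closed subset of $\bG^r$ meets $G^r$ in a null set.

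The symbol $C_d$ denotes various constants depending only on $d$. The positive constants $c,C$, and those implied by $O(\cdot)$, may depend on $G$ and on the generators, but not on word lengths or on the precision.

Call a finite set $S\subset G$ \emph{rich} if, for every sufficiently large integer $N$, there is a real number $\ell$ with $N^{2/3}\le\ell\le2d^2N$ such that:
\begin{itemize}
\item[(R1)] $B_S(50d\ell)$ contains an $e^{-N}$-separated set with at least $e^\ell$ elements;
\item[(R2)] for every integer $\beta\in[N/4,3N/4]$ there is $\gamma\in B_S(50d\ell)$ with
$$ \bigl|\,\log|\gamma-1|+\beta\,\bigr|\le\ell N^{-1/3}. $$
\end{itemize}
Richness is a Borel condition, and it passes to larger finite sets.

\begin{thm}\label{rich}
For almost every $(x_0,x_1)\in G^2$, the set $\{x_0,x_1\}$ is rich.
\end{thm}

We prepare the proof with two facts on polynomials, which may have matrix coefficients over $\bar k$. A \emph{cell} in $k$ is a half-open dyadic interval if $k=\R$, and a ball otherwise. The next larger cell containing a given one is its \emph{parent}. It has $\kappa$ times the measure, where $\kappa$ depends only on $k$.

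\begin{lemma}\label{poly}
Let $m\ge1$ and $0<\theta\le1$.
\begin{itemize}
\item[(i)] Let $\deg f\le m$, $z\in\bar k$ and $\rho>0$. The set of $s\in k$ with $|s-z|\le\rho$ and $|f(s)|<(\theta/2)^m|f(z)|$ has measure at most $2m\theta\rho$.
\item[(ii)] Let $I$ be a cell, let $\delta>0$, and let $\cF$ be a finite family of polynomials of degree at most $m$, each with $\sup_I|f|>\delta$. For all $s\in I$ outside a set of measure at most $2\kappa m\theta\vol(I)$, the following holds. If $|f(s)|<\delta$ for some $f\in\cF$, then
$$ (\theta/2)^m\delta\le|\tilde f(s)|\le\delta\quad\text{for some }\tilde f\in\cF. $$
\end{itemize}
\end{lemma}

It is essential that the bound in (ii) does not involve the size of $\cF$.

\begin{proof}
(i) By passing to an entry which is largest at $z$, we may assume that $f$ is scalar and nonzero. Outside a set of measure at most $2m\theta\rho$, we have $|s-\alpha|\ge\theta\rho$ for all roots $\alpha$ of $f$. Then $|z-\alpha|\le\rho+|s-\alpha|\le(2/\theta)|s-\alpha|$. Take the product over the roots.

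(ii) Consider the maximal cells $J\subset I$ for which there is $f_J\in\cF$ with $\sup_J|f_J|\le\delta$. They are disjoint and different from $I$. By continuity they cover all $s\in I$ at which some $f\in\cF$ has $|f(s)|<\delta$. By maximality, the parent of $J$ contains a point $z$ with $|f_J(z)|>\delta$. So (i) gives $|f_J|\ge(\theta/2)^m\delta$ on $J$, outside a set of measure at most $2m\theta\kappa\vol(J)$. Now sum over $J$.
\end{proof}

Next, we need the bound of \cite{KR} in our generality. Its proof is given in the Appendix.

\begin{prop}\label{weak}
For almost every $(x_0,x_1)\in G^2$ there is $C$ such that $|w(x_0,x_1)-1|\ge e^{-Cn^2}$ for all reduced words $w$ of length $n\ge1$.
\end{prop}

We now construct a curve along which $x_1$ will be moved. For almost every $x_0$, the Zariski closure of $\langle x_0\rangle$ is a maximal $k$-torus $T$. Indeed, almost every element is semisimple, and the conjugates of the kernel of a nontrivial character of a maximal torus lie in a proper closed subset. There are only countably many characters.

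Fix such an $x_0$. Let $k'=k(\zeta)$, $\zeta\ne0$, be a finite Galois extension which splits $T$, and let $\lambda$ be a regular cocharacter of $T$. With $a:=\max_\alpha\langle\alpha,\lambda\rangle$, where $\alpha$ runs through the roots, put
$$ \tau(s):=\prod_{\sigma\in{\rm Gal}(k'/k)}({}^\sigma\!\lambda)(1+s\,\sigma\zeta),\qquad
q(s):=\prod_{\sigma\in{\rm Gal}(k'/k)}(1+s\,\sigma\zeta)^a. $$
Then $\tau$ is a rational curve in $T$, defined over $k$, with $\tau(0)=1$. Choose a cell $I\ni0$ on which $\tau(s)\in G$ and $1/2\le|q(s)|\le2$.

The Galois group permutes the roots, so $q\tau$ is a polynomial matrix. Since the root system is irreducible, exactly one root has $\langle\alpha,\lambda\rangle=-a$. Therefore the value of $q\tau$ at $s_0:=-1/\zeta$ has rank one. It is a map
\begin{equation}\label{rankone}
(q\tau)(s_0):\ y\mapsto v^*(y)\,v
\end{equation}
on $V:=\g\otimes k'$, with nonzero $v\in V$ and $v^*\in V^*$.

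Put $x_0':=x_1x_0x_1^{-1}$ and $\Delta:=\langle x_0,x_0'\rangle$. \emph{The element $x_0'$ does not change when $x_1$ is replaced by $x_1\tau(s)$.} For almost every $x_1$, the group $\Delta$ is Zariski dense. To see this, note that its closure $H$ is generated by $T$ and $x_1Tx_1^{-1}$, so $H$ is connected and $x_1\in H\,N_{\bG}(T)$. Only finitely many closed connected subgroups contain $T$ (see \cite[13.20]{Bo}), and for $H\ne\bG$ the set $H\,N_{\bG}(T)$ is closed and proper.

On the projective space of $V$ we use the standard metric $\dist(y,y')=\|y\wedge y'\|/(\|y\|\,\|y'\|)$, formed with Hermitian norms if $k=\R$ and maximum norms otherwise. The group $G$ acts by uniformly bi-Lipschitz maps, and
\begin{equation}\label{proj}
|y-y'|\ge c\,|y|\dist(y,y').
\end{equation}

\begin{prop}\label{blocks}
Assume that $\Delta$ is Zariski dense and that $(x_0,x_1)$ satisfies Proposition \ref{weak}. For every large $n$ there is a set $U$ of words of length at most $n+O(1)$ in $x_0,x_0'$, with $e^{n/(2d+2)}\le\#U\le2^n$, such that
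$$ |v^*(ux_1v)|\ge c\quad\text{and}\quad\dist(ux_1v,u'x_1v)\ge e^{-Cn^2} $$
for all distinct $u,u'\in U$.
\end{prop}

\begin{proof}
The $\bG$-orbit of $x_1v$ is irreducible and spans $V$, so $\Delta x_1v$ lies in no finite union of hyperplanes. Hence there are $\delta_0,\dots,\delta_d\in\Delta$ such that any $d$ of the vectors $v_j:=\delta_jx_1v$ form a basis. The kernel of the linear map $L\mapsto(Lv_j\wedge v_j)_j$ consists of the scalars. Since every $g\in G$ has the eigenvalue $1$, its distance from the scalars is at least $c|g-1|$. Thus
$$ \max_j\dist(gv_j,v_j)\ge c|g-1|\qquad(g\in G). $$

Consider the $2^n$ positive words of length $n$ in $x_0,x_0'$. By Proposition \ref{weak}, any two of them, $w\ne w'$, satisfy $\max_j\dist(wv_j,w'v_j)\ge3\eta$ with $\eta=e^{-Cn^2}$. For each $j$ choose a maximal $\eta$-separated set $P_j$ among the points $wv_j$. A word is determined by a tuple of nearest points in $P_0\times\dots\times P_d$, so $\#P_j\ge2^{n/(d+1)}$ for some $j$.

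Finally, choose $d$ elements $\delta'\in\Delta$ such that the forms $v^*\circ\delta'$ span $V^*$. One of them satisfies $|v^*(\delta'wv_j)|\ge c$ for at least $\#P_j/d$ of the points of $P_j$. The corresponding elements $\delta'w\delta_j$ form the set $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rich}]
Fix $(x_0,x_1)$ as in Proposition \ref{blocks}. We show that $\{x_0,x_1\tau(s)\}$ is rich for almost every $s\in I$. As $\tau$ and $I$ depend only on $x_0$, the theorem then follows from Fubini's theorem and the right invariance of Haar measure.

Let $N$ be large, and take $U$ as above with $n:=\lceil N^{0.4}\rceil$. For $\bu=(u_1,\dots,u_j)\in U^j$ put
$$ W_\bu(s):=u_1x_1\tau(s)\,u_2x_1\tau(s)\cdots u_jx_1\tau(s). $$
This is a word of length at most $4jn$ in $x_0$ and $x_1\tau(s)$, but its degree in $s$ is only $O(j)$. Let $\cF_i$ be the family of all polynomials
$$ f=q^j\,(W_\bu-W_{\bu'}),\qquad 1\le j\le i,\quad\bu,\bu'\in U^j,\quad u_1\ne u_1'. $$
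It has at most $i4^{in}$ members. They have degree $O(i)$ and satisfy
\begin{equation}\label{compare}
|f(s)|=e^{O(i)}\,|W_\bu(s)^{-1}W_{\bu'}(s)-1|\qquad(s\in I).
\end{equation}
By \eqref{rankone}, the value of $q^jW_\bu$ at $s_0$ maps $v$ to
$$ v^*(v)\prod_{l=2}^jv^*(u_lx_1v)\cdot u_1x_1v. $$
Hence \eqref{proj} and Proposition \ref{blocks} give
$$ |f(s_0)|\ge e^{-C(i+n^2)}\ge e^{-O(N^{0.8})}\qquad(f\in\cF_i,\ i\le N^{0.7}). $$
For these $f$, Lemma \ref{poly}(i) with $z=s_0$ and $\theta=c/i$ shows that $\sup_I|f|>e^{-N/4}$.

We claim that, for almost every $s\in I$, the following two statements hold for all large $N$.
\begin{itemize}
\item[(A)] If $i\le N^{0.29}$, then $|f(s)|\ge e^{-4N/5}$ for all $f\in\cF_i$.
\item[(B)] Let $i\le N^{0.7}$ and let $\beta\in[N/4,3N/4]$ be an integer. If some $f\in\cF_i$ has $|f(s)|<e^{-\beta}$, then some $\tilde f\in\cF_i$ has $\log|\tilde f(s)|=-\beta+O(i\log N)$.
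\end{itemize}
For (A), apply Lemma \ref{poly}(i) with $z=s_0$ and $\theta=e^{-N^{0.7}}$ to each of the $e^{O(N^{0.69})}$ polynomials. This gives $|f(s)|\ge e^{-O(N^{0.99})}$ outside a set of total measure $O(N^{-2})$. For (B), apply Lemma \ref{poly}(ii) with $\theta=N^{-5}$ to each pair $(i,\beta)$. The exceptional sets again have total measure $O(N^{-2})$. The claim follows from the Borel--Cantelli lemma.

Fix such an $s$ and a large $N$. Let $i$ be the least integer for which $|W_\bu(s)-W_{\bu'}(s)|<e^{-N}$ for two distinct $\bu,\bu'\in U^i$, and put
$$ \ell:=(i-1)\log\#U. $$
The $e^\ell$ elements $W_\bu(s)$, $\bu\in U^{i-1}$, are $e^{-N}$-separated. They lie in a bounded subset of $E$, so $\ell\le2d^2N$ and $i=O(N^{0.6})$.

Cancelling the common initial segment of the two close words, we find $f\in\cF_i$ with $|f(s)|\le e^{-N+O(i)}<e^{-4N/5}$. By (A) we have $i>N^{0.29}$, and so $\ell\ge cN^{0.69}\ge N^{2/3}$. By (B) and \eqref{compare}, for each integer $\beta\in[N/4,3N/4]$ there is a word $\gamma$ of length at most $8in$ with
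$$ \log|\gamma-1|=-\beta+O(i\log N). $$
Since $\ell\ge in/(4d+4)$ and $d\ge3$, we have $8in\le50d\ell$ and $i\log N=o(\ell N^{-1/3})$. This proves (R1) and (R2).
\end{proof}

\section{Construction of short approximating words}\label{construction}

The second half of the argument applies to a fixed generating set.

\begin{thm}\label{fill}
If $S$ is rich and generates a dense subgroup of $G$, then $\limsup_{t\to\infty}D_S(t)/t\le C_d$.
\end{thm}

We write $B=B_S$ and $D=D_S$. The function $D$ is finite and non-decreasing. We identify $X\in\g$ with $\ad X\in E$ and denote the action of $L\in E$ on $\g$ by $L(X)$, so that $g(X)=gXg^{-1}$ for $g\in G$. By irreducibility, $\g$ has trivial centre and $[\g,\g]=\g$. By Burnside's theorem and Zariski density, $\langle S\rangle$ contains a basis $\Sigma$ of $E$.

Since $G$ is an analytic submanifold of $E$ with tangent space $\g$ at $1$, every $g\in G$ near $1$ has the form $1+X+O(|X|^2)$ with $X\in\g$ and $|X|$ comparable to $|g-1|$. For group commutators we have
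\begin{equation}\label{comm}
[1+P,1+Q]=1+(PQ-QP)(1+P)^{-1}(1+Q)^{-1}.
\end{equation}

Let $N$ be large and let $\ell$ be as in the definition of richness. Put $K:=16d$. Choose $\varpi\in k$, a power of $1/2$ if $k=\R$, such that
$$ b:=-\log|\varpi|=\ell N^{-1/4}+O(1), $$
and let $n$ be the least multiple of $K$ with $nb\ge N+b$. The bounds on $\ell$ give
\begin{equation}\label{sizes}
\begin{gathered}
cN^{5/12}\le b\le CN^{3/4},\qquad \ell N^{-1/3}=o(b),\\
nb=N+o(N),\qquad n\log N=o(\ell).
\end{gathered}
\end{equation}

Our first proposition says that short words can apply a prescribed linear map, scaled by a prescribed power of $\varpi$, to a group element.

\begin{prop}\label{realise}
Let $t\in(3n,5n]$ be an integer, and let $\Lambda:E\to\g$ be a linear map whose matrix entries have absolute value at most $1$. There is a linear map $\Lambda':E\to\g$ with
\begin{equation}\label{perturb}
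|\Lambda'(L)-\Lambda(L)|\le e^{-Kb}|L|\qquad(L\in E)
\end{equation}
such that, for every $u\in B(50d\ell)$, some word of length at most $C_d\bigl(\ell+D((K+3)b)\bigr)$ is equal to
$$ 1+\varpi^t\Lambda'(u)+O(e^{-(6n-4)b}). $$
\end{prop}

\begin{proof}
For $0\ne X\in\g$, the vectors $h(X)$, $h\in\Sigma$, span $\g$. By compactness of projective space, $\max_{h\in\Sigma}|[X,h(X)]|\ge c|X|^2$. So, by \eqref{comm}, for every $g$ near $1$ there is $h\in\Sigma$ such that $|[g,hgh^{-1}]-1|$ is comparable to $|g-1|^2$. We apply this three times to the element given by (R2) for $\beta=\lfloor(t-3/2)b/8\rfloor$. In view of \eqref{sizes}, we obtain $\gamma\in B(C_d\ell)$ with
$$ \gamma=1+X+O(|X|^2),\qquad e^{-(t-1)b}\le|X|\le e^{-(t-2)b}. $$

Next, consider the map $G^\Sigma\to E$, $(y_h)\mapsto\sum_{h\in\Sigma}(hy_h-h)$. The image of its differential at the identity is the left ideal generated by $\ad\g$. This ideal is $E$, because the elements of $\ad\g$ have no common kernel. By the implicit function theorem there is $\mu\in k^\times$, independent of $N$, such that every $L\in E$ with $|L|\le|\mu|$ is a sum of $2d^2$ elements of $\pm G$.

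Write $\Lambda(L)=\sum_{a=1}^d(P_aL)(e_a)$ with $P_a\in E$, $|P_a|\le1$. Choose $Q_a\in E$ with $Q_a(X)=\mu^{-1}\varpi^te_a$ and $|Q_a|=O(e^{-b})$. Expanding $\mu P_a$ and $Q_a$ as just described, we get
$$ \varpi^t\Lambda(L)=\sum_{\nu=1}^{4d^5}\epsilon_\nu\,(h_\nu Lh_\nu')(X),\qquad\epsilon_\nu=\pm1,\quad h_\nu,h_\nu'\in G. $$
Choose $g_\nu,g_\nu'\in B(D((K+3)b))$ within distance $e^{-(K+3)b}$ of $h_\nu,h_\nu'$, and define $\Lambda'$ by the same formula with $g_\nu,g_\nu'$. Then $|\Lambda'(L)-\Lambda(L)|=O(e^{-(K+1)b}|L|)$, which gives \eqref{perturb}. The required word is
$$ \prod_\nu(g_\nu ug_\nu')\,\gamma^{\epsilon_\nu}(g_\nu ug_\nu')^{-1}=1+\varpi^t\Lambda'(u)+O(|X|^2). \qedhere $$
\end{proof}

For $j\in\Z$, let $\cD_j$ be the partition of $k^m$ into the cubes $\varpi^j(z+[0,1)^m)$, $z\in\Z^m$, if $k=\R$, and into balls of diameter $|\varpi|^j$ otherwise. We call its parts cubes in both cases. The partitions are nested, and a cube of $\cD_j$ has diameter $e^{-jb}$ and measure $e^{-jmb}$. We use them on $E$ and on $\g$. Let $A$ be the separated set given by (R1), and put
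$$ M:=\lceil16d^2Knb/\ell\rceil\le C_dN/\ell. $$

\begin{prop}\label{entropy}
There are $t_1,\dots,t_M$ and $\Lambda_1,\dots,\Lambda_M$ as in Proposition \ref{realise} with the following property. For any linear maps $\Lambda_i'$ related to the $\Lambda_i$ by \eqref{perturb}, the sums
\begin{equation}\label{sum}
Z=\sum_{i=1}^M\varpi^{t_i}\Lambda_i'(u_i),\qquad u_i\in A,
\end{equation}
meet at least $e^{(d-1/8)nb}$ cubes of $\cD_{5n}$ inside a single cube of $\cD_{4n}$.
\end{prop}

\begin{proof}
\emph{Step 1: a regular subset.} Distinct points of $A$ lie in distinct cubes of $\cD_n$. At the cost of a bounded factor, we restrict $A$ to one cube of $\cD_0$. Then, for $j=n-1,\dots,0$ in turn, we sort the occupied cubes of $\cD_j$ according to the interval $[2^l,2^{l+1})$ containing their number of occupied subcubes in $\cD_{j+1}$. We keep the class with the most points, and keep exactly $R_j:=2^l$ occupied subcubes in each of its cubes. These subcubes all contain equally many points, so each round costs a factor $O(b)$.

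In the resulting set $A'$, every occupied cube of $\cD_j$ has exactly $R_j$ occupied subcubes, of equal weight. By \eqref{sizes}, $\sum_j\log R_j=\log\#A'\ge\ell-o(\ell)$. Put $m_j:=\max(0,\log R_j-d^2\log3)$ for $0\le j<n$, and $m_j:=0$ for all other integers $j$. Then
\begin{equation}\label{mj}
0\le m_j\le d^2b,\qquad\sum_jm_j\ge\ell/2.
\end{equation}
Points at distance less than $e^{-(j+1)b}$ lie in equal or adjacent cubes of $\cD_{j+1}$. Hence, if $u,\tilde u$ are independent and uniform in the part of $A'$ lying in one cube of $\cD_j$, then
\begin{equation}\label{close}
\mathbb P\bigl(|u-\tilde u|<e^{-(j+1)b}\bigr)\le e^{-m_j}.
\end{equation}

\emph{Step 2: entropy and collisions.} Fix any $t_i,\Lambda_i,\Lambda_i'$, and let the $u_i$ in \eqref{sum} be independent and uniform in $A'$. Let $Z_j$ be the cube of $\cD_j$ containing $Z$, and let $H$ denote Shannon entropy. With $J:=\{4n,4n+K,\dots,5n-K\}$, we have
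$$ H(Z_{5n}\mid Z_{4n})=\sum_{j\in J}H(Z_{j+K}\mid Z_j). $$

Fix $j\in J$. Let $\omega$ record, for every $i$, the cube of $\cD_{j-t_i}$ containing $u_i$. Let $(\tilde u_i)$ be a conditionally independent copy of $(u_i)$ given $\omega$, with corresponding sum $\tilde Z$. Put $y_i:=\varpi^{t_i-j}(u_i-\tilde u_i)$. Then $|y_i|\le1$ and $Z-\tilde Z=\varpi^j\sum_i\Lambda_i'(y_i)$. Given $\omega$, the point $Z$ thus lies in one of $O(M^d)$ cubes of $\cD_j$, and so
$$ H(Z_{j+K}\mid Z_j)\ge H(Z_{j+K}\mid Z_j,\omega)\ge H(Z_{j+K}\mid\omega)-O(\log N). $$
By Jensen's inequality, $H(Z_{j+K}\mid\omega)\ge-\log\mathbb P(Z_{j+K}=\tilde Z_{j+K})$. By \eqref{perturb}, this probability is at most
$$ p_j:=\mathbb P\Bigl(\bigl|\textstyle\sum_i\Lambda_i(y_i)\bigr|\le(M+1)e^{-Kb}\Bigr), $$
which does not depend on the $\Lambda_i'$. Therefore
\begin{equation}\label{lower}
H(Z_{5n}\mid Z_{4n})\ge\sum_{j\in J}(-\log p_j)-O(n\log N).
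\end{equation}

\emph{Step 3: averaging.} Choose the $t_i$ uniformly among the integers in $(3n,5n]$ and the entries of the $\Lambda_i$ uniformly in the unit ball of $k$, all independently. For $j\in J$, the difference $j-t_i$ takes every value in $[0,n)$ with probability $1/(2n)$. By \eqref{mj}, the sum $\sum_im_{j-t_i}$ has mean at least $M\ell/(4n)\ge4d^2Kb$, and its variance is at most $d^2b$ times its mean. Chebyshev's inequality shows that
$$ \sum_im_{j-t_i}\ge dKb $$
with probability at least $1-1/K$.

Fix $t_i$ for which this holds. The $y_i$ are independent, so by \eqref{close} the probability that $|y_i|<e^{-b}$ for all $i$ is at most $e^{-dKb}$. Otherwise, some entry of some $y_i$ has absolute value at least $e^{-b}$. Averaging over the $d$ coefficients of $\Lambda_i$ which multiply that entry, we see that the event defining $p_j$ then has probability at most $(CMe^{-(K-1)b})^d$. So the mean of $p_j$ over the $\Lambda_i$ is at most $N^{O(1)}e^{-d(K-1)b}$.

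Since $-\log p_j\ge0$ in all cases, Jensen's inequality gives
$$ \mathbb E(-\log p_j)\ge(1-1/K)\,d(K-1)b-O(\log N). $$
There are $n/K$ values of $j$. Hence, for some choice of the $t_i$ and $\Lambda_i$, the right hand side of \eqref{lower} is at least
$$ (1-1/K)^2dnb-O(n\log N)\ge(1-2/K)\,dnb=(d-1/8)nb. $$
The entropy of a variable is at most the logarithm of its number of values, so the proposition follows.
\end{proof}

Taking brackets turns a set of nearly full dimension into a ball. This is a standard Fourier argument, which we include in the Appendix.

\begin{prop}\label{bracket}
Let $R$ be sufficiently large and let $\Omega$ be a compact subset of the unit ball of $\g$ with $\vol(\Omega)\ge R^{-1/4}$. Then every $Y\in\g$ with $|Y|\le c/R$ is a sum of $4d+4$ terms $\pm[X,X']$ with $X,X'\in\Omega$. The constants do not depend on $\Omega$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{fill}]
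Take $t_i,\Lambda_i$ from Proposition \ref{entropy}, and then $\Lambda_i'$ from Proposition \ref{realise}. Put $\Theta(N):=\sup_{1\le t\le N}D(t)/t$. For every sum $Z$ in \eqref{sum}, a product of $M$ of the words from Proposition \ref{realise} equals $1+Z+O(e^{-5nb})$. Its length is at most
$$ MC_d\bigl(\ell+D((K+3)b)\bigr)\le C_dL_N,\qquad L_N:=N\bigl(1+N^{-1/4}\Theta(N)\bigr). $$

Let $\Omega_0$ be the closure of the union of the small cubes in Proposition \ref{entropy}, let $Z^0\in\Omega_0$ be one of the sums, and put $\Omega:=\varpi^{-4n}(\Omega_0-Z^0)$. This set lies in the unit ball and has measure at least $e^{-nb/8}$. Dividing by the word belonging to $Z^0$, we find for every $X\in\Omega$ an element
$$ 1+\varpi^{4n}X+O(e^{-5nb})\in B(C_dL_N). $$
By \eqref{comm}, the commutator of two such elements is $1+\varpi^{8n}[X,X']+O(e^{-9nb})$. Proposition \ref{bracket} with $R=e^{nb/2}$ now shows that $B(C_dL_N)$ contains an element $1+Y+O(e^{-9nb})$ for every $Y\in\g$ with $|Y|\le ce^{-8.5nb}$.

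Let $g\in G$, and choose $w\in B(D(8.6N))$ within distance $e^{-8.6N}$ of $g$. Then $w^{-1}g=1+Y+O(|Y|^2)$ with $Y$ in this range, because $nb=N+o(N)$. Since $nb\ge N+b$, we conclude that for all large $N$
\begin{equation}\label{rec}
D(9N)\le D(8.6N)+C_dN\bigl(1+N^{-1/4}\Theta(N)\bigr).
\end{equation}

Fix the constant $C_d$ in \eqref{rec}. Choose $t_0\ge1000$ such that \eqref{rec} and $C_dN^{-1/4}\le0.1$ hold for $N\ge t_0/9$, and put $a:=\max(\Theta(t_0),10C_d)$. We show by induction on $\lceil t\rceil$ that $D(t)\le at$ for all $t\ge1$. This is clear for $t\le t_0$. For $t>t_0$ let $N=\lceil t/9\rceil$. Then $8.6N\le t-1$, and
$$ D(t)\le8.6aN+C_dN+0.1aN\le8.8aN\le at. $$
So $\Theta$ is bounded. By \eqref{rec}, the number $a_\infty:=\limsup D(t)/t$ satisfies $9a_\infty\le8.6a_\infty+C_d$, that is, $a_\infty\le2.5\,C_d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\bG$ is adjoint, apply Theorem \ref{rich} to the first two entries of $S$, and then Theorem \ref{fill}.

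In general, let $\pi$ be the isogeny onto the adjoint group. The kernel of $d\pi$ is a proper invariant subspace of $\g$, hence zero. So $\pi$ is a local analytic isomorphism from $G$ onto a compact open subgroup, and it maps Haar measure to Haar measure. The order $z$ of its central kernel is at most $d$ and is invertible in $k$. Every $g\in G$ near $1$ is therefore of the form $h^z$ with $h\in G$. If $\pi(w)$ is within $\varepsilon$ of $\pi(h)$, then $w$ is within $O(\varepsilon)$ of $h\ker\pi$, and $w^z$ is within $O(\varepsilon)$ of $g$. An arbitrary element of $G$ is moved near $1$ by a word of bounded length. Thus $D_S(t)\le d\,D_{\pi(S)}(t+O(1))+O(1)$.
\end{proof}

\section{Towers of Cayley graphs and further questions}\label{towers}

Let $k$ be non-archimedean, with ring of integers $\mathcal O$ and maximal ideal $\mathfrak p$. Embed $\bG$ so that $G\le{\rm GL}(m,\mathcal O)$, and let $G_j$ be the kernel of reduction modulo $\mathfrak p^j$.

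\begin{cor}\label{cayley}
For almost every topologically generating $S\in G^r$ and all large $j$, the Cayley graph of $G/G_j$ with respect to $S$ has diameter at most $C_d\log[G:G_j]$. This applies to the towers ${\rm SL}(m,\Z/p^j)$ for all $m\ge2$ and $p$, and to ${\rm SL}(m,\F_q[t]/(t^j))$ for $\gcd(m,q)=1$.
\end{cor}

\begin{proof}
Let $\kappa=\#(\mathcal O/\mathfrak p)$. The diameter equals $D_S(j\log\kappa)$, and $\log[G:G_j]=dj\log\kappa+O(1)$.
\end{proof}

Now let $\Gamma\le{\rm GL}(9,\F_2[1/y])$ be the two-generator group called $G$ in \cite{PV}, and let $N_i$ be the normal subgroups which define the expanders there.

\begin{cor}
For almost every pair of topological generators of the pro-$2$ group $\varprojlim\Gamma/N_i$, the Cayley graphs of the groups $\Gamma/N_i$, of vertex degree $4$, have diameter $O(\log[\Gamma:N_i])$.
\end{cor}

\begin{proof}
The group $\Gamma$ is an arithmetic lattice in $\bG={\rm PGL}(1,\mathcal A)$, where $\mathcal A$ is a division algebra of degree $3$ over $\F_2(y)$, and the matrices describe its action on $\mathcal A$ by conjugation \cite{LSV}. In characteristic $2$, the adjoint representation of $\bG$ is absolutely irreducible and the isogeny ${\rm SL}(1,\mathcal A)\to\bG$ is separable. By strong approximation \cite{Pr}, the closure $G$ of $\Gamma$ in $\bG(\F_2((1/y)))$ is open. The definition of the $N_i$ gives $N_{3j+2}\le\Gamma\cap G_{j+1}\le N_{3j}$. So $G=\varprojlim\Gamma/N_i$, and Corollary \ref{cayley} applies.
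\end{proof}

Since this pro-$2$ group has Frattini quotient $\F_2^2$, a random pair generates it with probability $3/8$.

Two familiar strengthenings of Theorem \ref{main} remain beyond our method.

\begin{conj}\label{gap}
Almost every topologically generating $S\in G^r$ has a spectral gap on $L^2(G)$. In particular, the graphs in Corollary \ref{cayley} are expanders.
\end{conj}

\begin{conj}\label{every}
Every finite topologically generating set $S\subset G$ satisfies $D_S(t)=O(t)$.
\end{conj}

The words constructed in Section \ref{construction} form an exponentially small proportion of all words, so they give too little information on the random walk for Conjecture \ref{gap}. As for Conjecture \ref{every}, the randomness of the generators is used only in Section \ref{random}: by Theorem \ref{fill}, the conjecture holds for every rich generating set in an adjoint group.

\section{Appendix}

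We supply the two proofs which were postponed.

\begin{proof}[Proof of Proposition \ref{weak}]
Over $\bar k$, the group $\bG$ is isomorphic to a split group defined over a subfield $F=\mathbb Q$ or $\F_p(t)$ of $k$. The $F$-points of the split group contain a free pair $g=(g_0,g_1)$, by \cite{Ti}. For a reduced word $w$ of length $n\ge1$, the nonzero matrix $w(g)-1$ has entries in $F$ of logarithmic height $O(n)$ in a suitable fixed basis. Hence $|w(g)-1|\ge e^{-Cn}$.

Connected reductive groups are unirational over their field of definition \cite[Theorem 18.2]{Bo}. So there is a dominant $k$-rational map $\phi=(\phi_0,\phi_1)$ from an affine space $\mathbb A^m$ to $\bG^2$. After translations, $\phi$ is regular at $0$ and $\phi(0)=(1,1)$. Let $Q$ be a common denominator of the matrices $\phi_0^{\pm1},\phi_1^{\pm1}$ with $Q(0)=1$. Choose a cell $I\ni0$ such that $\phi(I^m)\subset G^2$ and $1/2\le|Q|\le2$ on $I^m$.

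The image of $\{Q\ne0\}$ contains a dense Zariski open set. Thus, for almost every $x\in G^2$, there is $z\in\bar k^m$ with $Q(z)\ne0$ and $x\phi(z)=g$. Fix such $x$ and $z$. The polynomial
$$ f_w(s):=Q(s)^n\bigl(w(x\phi(s))-1\bigr) $$
has degree $O(n)$ and satisfies $|f_w(z)|\ge e^{-O(n)}$. Replace the coordinates of $z$ by those of $s\in I^m$ one at a time, applying Lemma \ref{poly}(i) with $\theta=4^{-n}$ at each step. This gives $|f_w(s)|\ge e^{-O(n^2)}$ outside a set of measure $O(n4^{-n})$.

There are $4\cdot3^{n-1}$ reduced words of length $n$, and each $f_w$ vanishes only on a null set. By the Borel--Cantelli lemma, the pair $x\phi(s)$ has the required property for almost every $s\in I^m$. Fubini's theorem and the invariance of Haar measure finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bracket}]
Let $\nu$ be the distribution of $[X,X']$, where $X,X'$ are independent and uniform in $\Omega$. Fix a nontrivial additive character $\chi$ of $k$. For $\xi\in\g^*$ put
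$$ \widehat\nu(\xi)=\vol(\Omega)^{-2}\int_\Omega\int_\Omega\chi\bigl(\xi([X,X'])\bigr)\,dX\,dX'. $$
Since $[\g,\g]=\g$, some coefficient $\lambda=\xi([e_i,e_j])$ satisfies $|\lambda|\ge c|\xi|$. Fix all coordinates except $X_i$ and $X_j'$. The phase is then $\lambda X_iX_j'$ plus a function of $X_i$ plus a function of $X_j'$. By Plancherel's theorem, the integral over these two coordinates is at most $C|\lambda|^{-1/2}$ times the geometric mean of the measures of the two slices of $\Omega$. Integrating over the other coordinates and using the Cauchy--Schwarz inequality, we obtain
$$ |\widehat\nu(\xi)|\le C\vol(\Omega)^{-1}|\xi|^{-1/2}\le C|\xi|^{-1/4}\qquad\text{for }|\xi|\ge R. $$

The convolution of $2d+2$ copies of $\nu$ and $2d+2$ copies of its reflection therefore has a continuous density. Up to a positive constant, this density is
$$ F(Y)=\int|\widehat\nu(\xi)|^{4d+4}\,{\rm Re}\,\chi(\xi(Y))\,d\xi. $$
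The region $|\xi|>R$ contributes $O(1/R)$. If $|Y|\le c/R$, then ${\rm Re}\,\chi(\xi(Y))\ge1/2$ for $|\xi|\le R$. Moreover, $|\widehat\nu|\ge1/2$ on a fixed ball around $0$, because $\nu$ is supported in a fixed bounded set. Hence $F(Y)>0$ for large $R$. So $Y$ lies in the support of the convolution, which is contained in the compact set of sums described in the proposition.
\end{proof}

\end{document}
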